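# Naturality of quantum tori under all Poisson coordinate changes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum coordinate changes of higher Teichmüller theory, including those behind the naturality of quantum trace maps, are compositions of quantum mutations. We construct quantum coordinate changes without assuming such a decomposition. Any two log-canonical coordinate systems on a Poisson field of characteristic zero are related by a canonical isomorphism between the skew fields of fractions of their quantum tori. These isomorphisms are rational in $q$, have the right classical limits, and compose consistently. As an application we prove, in all dimensions, Kontsevich's conjecture on the quantization of birational symplectomorphisms of a torus. The proof carries Fedosov quantization through the flips of the minimal model program.

**Contents.** 1. Introduction. 2. Log-canonical charts and their models. 3. Flips between two models. 4. Formal quantum coordinate changes. 5. Naturality of quantum tori. 6. Consequences and conjectures.

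## 1. Introduction

### 1.1. Quantization of birational symplectomorphisms of tori

Let $\mathbf k$ be a field of characteristic zero, and let $K\supset\mathbf k$ be a field with a $\mathbf k$-bilinear Poisson bracket. A *log-canonical chart* $\Gamma$ on $K$, or simply a *chart*, consists of a lattice $M$, a skew-symmetric form $\langle\,,\rangle:M\times M\to\mathbb Z$, and a homomorphism $M\to K^\times$, $a\mapsto X^a$. We require that these identify $K$ with the fraction field of $\mathbf k[M]$, and that
$$\{X^a,X^b\}=\langle a,b\rangle X^{a+b}.$$
The *quantum torus* $\mathcal X^q_\Gamma$ is the $\mathbf k(q)$-algebra with basis $\mathbf X^a$, $a\in M$, and product
$$\mathbf X^a\mathbf X^b=q^{\langle a,b\rangle}\mathbf X^{a+b}.$$
Its $*$-structure is the anti-involution that fixes $\mathbf k$ and each $\mathbf X^a$, and inverts $q$. Putting $q=e^{\hbar/2}$ embeds the skew field $\mathrm{Frac}(\mathcal X^q_\Gamma)$ into $K((\hbar))$ with the Moyal product. An element has *classical limit* $f\in K$ if its expansion is $f+O(\hbar)$.

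To quantize a variety by charts, one has to quantize the coordinate changes consistently. For cluster varieties, a mutation is quantized by conjugation with the quantum dilogarithm [BZ05] [FG09], and relations among mutations survive quantization [KN11]. Kim [K21] extended these maps to cube-root quantum tori in order to state and prove the naturality of the $\mathrm{SL}_3$ quantum trace; see [LY23] for $\mathrm{SL}_n$.

All these constructions begin with a decomposition into mutations, and some natural coordinate changes are not cluster transformations. One example is the Weyl group action on framed $\mathrm{PGL}_2$-local systems on a once-punctured surface [GS18]; see also [Z20].

Kontsevich [Kon09] conjectured that no decomposition is needed. He predicted a homomorphism from the whole group of birational symplectomorphisms of $\mathbb G_m^{2d}$ to the group of outer automorphisms of the skew field of the quantum torus, whose classical limit is the identity. This is a multiplicative relative of the conjecture of [BK05] on the Weyl algebra. For $d=1$ the group is generated by monomial maps, translations and one mutation [B13], so each element has some quantum lift. For $d>1$ we know of no set of generators, and of no earlier proof that lifts exist.

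**Theorem 1.1** (main application: Kontsevich's conjecture). *Let $\Gamma$ be a chart on $K$, of any rank. There is a group homomorphism*
$$\mathrm{Aut}_{\mathbf k}(K,\{\,,\})\longrightarrow \mathrm{Aut}_{\mathbf k(q)}\big(\mathrm{Frac}(\mathcal X^q_\Gamma)\big),\qquad \phi\mapsto\phi^q,$$
*such that $\phi^q(\mathbf X^a)$ has classical limit $\phi(X^a)$ for all $a\in M$. It remains injective modulo inner automorphisms.*

Thus the conjecture holds with actual automorphisms, and for degenerate and non-unimodular brackets as well. As usual in cluster theory, our $q$ is a square root of the commutation parameter.

### 1.2. Naturality of quantum tori

For $\alpha\in\mathbb Z$ put
$$F^q(x;\alpha)=\prod_{r=1}^{|\alpha|}\big(1+q^{(2r-1)\mathrm{sgn}(\alpha)}x\big)^{\mathrm{sgn}(\alpha)}.$$

**Theorem 1.2** (main theorem: naturality of quantum tori). *To every pair of charts $\Gamma,\Gamma'$ on $K$ one can associate a $\mathbf k(q)$-algebra isomorphism*
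$$\Phi^q_{\Gamma\Gamma'}:\mathrm{Frac}(\mathcal X^q_{\Gamma'})\to\mathrm{Frac}(\mathcal X^q_\Gamma),$$
*depending only on the coordinate change formula, with the following properties.*

- **(N1)** *The classical limit of $\Phi^q_{\Gamma\Gamma'}(\mathbf X'^a)$ is $X'^a$.*
- **(N2)** $\Phi^q_{\Gamma\Gamma''}=\Phi^q_{\Gamma\Gamma'}\circ\Phi^q_{\Gamma'\Gamma''}$.
- **(N3)** *If the coordinate change is monomial, $X'^a=\lambda_aX^{\iota(a)}$ with $\lambda_a\in\mathbf k^\times$, then $\mathbf X'^a\mapsto\lambda_a\mathbf X^{\iota(a)}$. If it is a mutation $X'^a=X^a(1+cX^m)^{v(a)}$, where $c\in\mathbf k^\times$ and $\langle m,\cdot\rangle=ev$ with $e>0$ and $v$ primitive, then*
$$\mathbf X'^a\mapsto \mathbf X^aF^{q^e}(c\mathbf X^m;v(a)).$$
- **(N4)** *$\Phi^q_{\Gamma\Gamma'}$ preserves the $*$-structures.*

Fedosov's construction identifies the formal quantizations of $K$ given by two charts, but only up to inner automorphisms, and only as power series in $\hbar$. We have to select one identification and show that it is rational in $q$.

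In §2 we compactify the two charts by blow-ups of toric varieties that have the same divisors. In §3 we connect the compactifications by flips, and show that the intermediate varieties are orbifolds outside codimension four. This is enough for each of them to carry a unique Fedosov quantization, and in §4 we show that these agree across each flip. In §5 the resulting coordinate change is recovered from finitely many linear equations over $\mathbf k(q)$.

Several ingredients are due to others. Blow-ups of toric varieties as models of cluster varieties come from [GHK15]. Canonical formal quantization is developed in [F94] [NT01] [BeK04] [PS04]. Comparing quantizations of birational symplectic varieties over a common contraction is an idea used in [Ka08] [BPW16]. Wall-crossing maps attached to a given seed are quantized in [DM21], by a different method. The new steps are the control of the boundary (Prop.2.4 and Prop.3.2) and the rationality in $q$ (Prop.5.3).

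## 2. Log-canonical charts and their models

Until §5.2 we assume that $\mathbf k$ is algebraically closed and that the form on $M$ is non-degenerate, of rank $2d>0$. Results quoted over $\mathbb C$ apply by the Lefschetz principle. The bracket is inverse to a 2-form $\omega$, which has constant coefficients in the forms $d\log X^a$ of any chart. Put $\Omega=\omega^d$.

### 2.1. Toric and symplectic valuations

A *valuation* means a divisorial valuation of $K/\mathbf k$ with value group $\mathbb Z$. We identify prime divisors with their valuations.

**Definition 2.1.** Put $A(\nu)=1+\mathrm{ord}_\nu\Omega$. A valuation $\nu$ is *toric* if $A(\nu)=0$. It is *symplectic* if $A(\nu)=1$ and $\omega$ is regular along $\nu$.

These notions do not depend on a chart. We use the following standard fact.

**(T)** If $x_1,\dots,x_n$ are coordinates on a rational function field, then $\bigwedge d\log x_i$ has order at least $-1$ along every valuation. Equality holds exactly for the valuations that are monomial in the $x_i$.

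Fix a chart, with torus $\mathbb T=\mathrm{Spec}\,\mathbf k[M]$. For primitive $v\in N=\mathrm{Hom}(M,\mathbb Z)$, let $m_v\in M$ be the primitive vector with $\langle m_v,\cdot\rangle=e_vv$ and $e_v>0$. Put $z_v=X^{m_v}$. Choose monomial coordinates $y,z_v,w_1,\dots,w_{2d-2}$ on $\mathbb T$, of $v$-weights $1,0,\dots,0$. Then, with a universal sign,
$$\omega=\pm e_v^{-1}\,d\log y\wedge d\log z_v+\omega_v. \tag{2.1}$$
Here $\omega_v$ has constant coefficients in $d\log z_v$ and the $d\log w_i$, and its part involving only the $w_i$ is non-degenerate.

Let $\nu_v$ be the monomial valuation of weight $v$. For $c\in\mathbf k^\times$ and $l\ge1$, let $\nu_{v,c,l}$ be the valuation that is monomial in $(y,z_v-c,w)$ with weights $(l,1,0)$.

**Lemma 2.2.** *The toric valuations are the $\nu_v$. The symplectic valuations are the prime divisors of $\mathbb T$ and the $\nu_{v,c,l}$.*

*Proof.* The first statement is (T). Let $\nu$ be symplectic. If it vanishes on all monomials, its center lies in $\mathbb T$, where $\Omega$ has no zeros. Then $A(\nu)=1$ forces the center to be a divisor.

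Otherwise $\nu(X^a)=l\,v(a)$ with $v$ primitive and $l\ge1$. By eq.(2.1), the residue of $\omega$ along $\nu$ is a non-zero multiple of $d\log z_v$ restricted to $\nu$. So $z_v$ restricts to a constant $c$. Up to a scalar, $\Omega$ is $(z_v-c)/z_v$ times the logarithmic volume form of $(y,z_v-c,w)$. Hence (T) gives $A(\nu)\ge\nu(z_v-c)\ge1$, with equality throughout only for $\nu_{v,c,l}$. The same formulas give the converse. ∎

### 2.2. Standard models

**Definition 2.3.** Let $P$ be a smooth projective toric compactification of $\mathbb T$, with boundary divisors $D_v$. Choose finitely many *marked pairs* $(v,c)$, each with an integer $k\ge1$, subject to these conditions:

- $v$ is a ray of the fan, and $z_v:P\to\mathbb P^1$ is a morphism;
- two different marked rays never span a cone.

For each marked pair, blow up $D_v\cap\{z_v=c\}$. Then blow up, $k-1$ more times, the intersection of the newest exceptional divisor with the strict transform of $D_v$. The resulting variety $Y$, with the strict transform $D$ of the toric boundary, is a *standard model* of the chart.

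The centers for different marked pairs are smooth and disjoint. So $Y$ is smooth and projective, and $D$ has simple normal crossings (snc). The exceptional divisors over $(v,c)$ are $E_l=\nu_{v,c,l}$ for $1\le l\le k$. Let $E_0$ be the closure of $\{z_v=c\}\subset\mathbb T$. We call the intersections $E_l\cap E_{l+1}$ the *nodes*.

Every divisor of $Y$ is toric or symplectic. Hence $\omega$ is a non-degenerate section of $\Omega^2_Y(\log D)$, and $K_Y+D\sim0$.

For $l\ge0$ let $\Gamma_l$ be the chart
$$X_l^a=X^a(1-z_v/c)^{-l\,v(a)}.$$
Near the center, $P$ is covered by affine toric charts with coordinates $(y,z_v,w)$ as in §2.1, where $D_v=\{y=0\}$ and some $w_i$ may vanish. Over such a chart, and near $z_v=c$, the complement of the nodes in $Y$ is covered by open sets $V_0,\dots,V_k$. The set $V_l$ has coordinates $(y_l,z_v,w)$, where $y_l=y(1-z_v/c)^{-l}$ is required to be invertible if $l<k$. In $V_l$ the divisor $z_v=c$ is $E_l$. Near the node $E_l\cap E_{l+1}$ the coordinates are $(y_l,y_{l+1}^{-1},w)$, with $y_l\,y_{l+1}^{-1}=1-z_v/c$.

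### 2.3. Compatible models for two charts

**Proposition 2.4** (compatible models). *Two charts $\Gamma,\Gamma'$ on $K$ have standard models $Y,Y'$ with a common open subset $U$ that contains the centers of all toric and all symplectic valuations. Any given finite set of such valuations can be taken to be divisors on $Y$.*

In particular $Y$ and $Y'$ have the same prime divisors.

*Proof.* **Step 1: the fibers $z_v=c$ are intrinsic.** Suppose $\nu_v=\nu'_{v'}$, and work in the residue field $\kappa$ of this valuation. Comparing residues in eq.(2.1) gives $e_v^{-1}d\log z_v=e_{v'}^{-1}d\log z'_{v'}$. Both $\mathbf k(z_v)$ and $\mathbf k(z'_{v'})$ are algebraically closed in $\kappa$. So they coincide, $z'_{v'}$ is a constant multiple of $z_v$, and $e_v=e_{v'}$. Restricting the difference of the two formulas (2.1) gives
$$\omega_v-\omega'_{v'}=\pm e_v^{-1}\,d\log(y'/y)\wedge d\log z_v\quad\text{on }\kappa. \tag{2.2}$$

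Let $\ell$ be the order of vanishing along $z_v=c$ on $\kappa=\mathbf k(z_v,w)$, and let $c'$ be the corresponding value of $z'_{v'}$. The residue of $\Omega$ has order zero along $\ell$, and $\ell(z'_{v'}-c')=1$. As in Lem.2.2, $\ell$ is therefore monomial in $(z'_{v'}-c',w')$, with some weights $(1,\beta)$.

By eq.(2.2), $\omega'_{v'}$ has zero residue along $\ell$. Since its $w'$-part is non-degenerate, $\beta=0$. Thus $\ell$ is also the order of vanishing along $z'_{v'}=c'$. From now on we identify the pairs $(v,c)$ and $(v',c')$.

Let $\mathcal V\subset K$ be the rank two valuation ring composed of $\nu_v$ and $\ell$. Let $R_0$ be the local ring at the generic point of $D_v\cap\{z_v=c\}$. Let $R_k$ be its $k$-th quadratic transform along $\mathcal V$; these are the local rings produced in Def.2.3. Define $R'_k$ similarly.

We use two results of [A56]. The union of the $R_k$ is $\mathcal V$. Also, a two-dimensional regular local ring that birationally dominates another one is an iterated quadratic transform of it. By the first, $R_k$ dominates $R'_0$ for large $k$. By the second,
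$$R_k=R'_{k'}\quad\text{for all large }k\text{ and suitable }k'. \tag{2.3}$$

**Step 2: almost all pairs need no blow-up.** Write the coordinates of $\Gamma'$ as ratios of finitely many $F_j\in\mathbf k[M]$. Call $(v,c)$ *bad* if $z_v-c$ divides the $v$-initial form of some $F_j$, or if the same happens with the two charts exchanged.

There are finitely many bad pairs. Indeed there are finitely many initial forms, each has finitely many binomial factors, and $m_v$ determines $v$.

If $(v,c)$ is not bad, each $X'^a$ is a monomial times a unit of $R_0$. So $R'_0\subset R_0$, and by symmetry $R_0=R'_0$.

**Step 3: the fans.** Mark all bad pairs, and any further pairs needed for the given valuations. Choose their integers $k,k'$ large and as in eq.(2.3).

The map $v\mapsto v'$ extends to an integral piecewise linear bijection $N_{\mathbb R}\to N'_{\mathbb R}$. Choose a complete fan $\Sigma_0$ on whose cones it is linear. We take $\Sigma_0$ so fine that it and its image refine the normal fans of the polynomials of Step 2, and the hyperplanes $m_v^\perp$ and $m_{v'}^\perp$ of the marked rays. We also require it to contain the marked rays and the given toric valuations.

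Choose one refinement of $\Sigma_0$ that is projective in $N_{\mathbb R}$, and one whose image is projective in $N'_{\mathbb R}$. Their common refinement is projective on both sides: add a small multiple of one strictly convex support function to the other. Star subdivisions then make it smooth and separate the marked rays. We obtain corresponding fans $\Sigma,\Sigma'$, and standard models $Y,Y'$.

**Step 4: centers.** It suffices to check that the center of each toric or symplectic valuation has the same local ring on $Y$ and on $Y'$.

At the generic point of a stratum of $P$, each $X'^a$ is a monomial times a unit. So $P\dashrightarrow P'$ is regular there, and by symmetry it is a local isomorphism. These points avoid the blown-up centers. This settles the toric valuations.

Next let $\nu=\nu_{v,c,l}$ be exceptional over $Y$. If $v$ is a ray of $\Sigma$, the local ring of its center is $R_k$ or $R_0$, and Steps 1 and 2 apply.

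Otherwise $v$ is interior to a cone $\sigma$ of dimension at least two. The center of $\nu$ on $P$ is then the generic point of the orbit of $\sigma$, or of the divisor $z_v=c$ in that orbit. It avoids the blown-up centers. Since $(v,c)$ is not bad, each $X'^a$ is again a monomial times a unit there. In particular $\nu(X'^a)=l\,v'(a)$, where $v'$ is not a ray of $\Sigma'$. So the same argument applies to $P'\dashrightarrow P$, and the local rings agree.

By symmetry, a symplectic valuation is exceptional over $Y$ if and only if it is exceptional over $Y'$. The remaining ones are divisors on both models. ∎

## 3. Flips between two models

Fix $Y,Y',U$ as in Prop.2.4.

### 3.1. The sequence of flips

**Proposition 3.1.** *There is a sequence of flips*
$$Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_n=Y',$$
*all of which are isomorphisms on $U$. Each $Y_i$ is projective and $\mathbb Q$-factorial, and is dlt together with the strict transform $D_i$ of $D$. The base $Z_i$ of the flip $Y_i\to Z_i\leftarrow Y_{i+1}$ has rational singularities. Both contractions are isomorphisms outside a closed subset of $Z_i$ of codimension at least three.*

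*Proof.* Let $H$ be ample on $Y$, and identify divisors on $Y$ and $Y'$. Choose $L$ such that $L$ and $L-H$ are very ample on $Y'$. A general $B\in|L-H|$ contains no stratum of $D$, because every stratum meets $U$.

For $0<\delta\ll\epsilon\ll1$, choose a general effective $H_1\sim_{\mathbb Q}\epsilon H+\delta D$, and put
$$\Delta=(1-\delta)D+H_1+\epsilon B.$$
Then $(Y,\Delta)$ is klt, $\Delta$ is big, and $K_Y+\Delta\sim_{\mathbb Q}\epsilon L$. By [BCHM10, Cor.1.4.2], the minimal model program with scaling for this pair terminates.

The system $|L|$ has no base points on $U$, so all $L$-negative curves avoid $U$. Hence every step is a flip and is an isomorphism on $U$. On the last model $L$ is semiample and defines a small morphism to the smooth variety $Y'$. This morphism must be an isomorphism.

The base of a klt flipping contraction has rational singularities [KM98]. The exceptional locus has codimension at least two and its fibers have positive dimension, so its image has codimension at least three. Finally, the log discrepancy of $\nu$ for $(Y_i,D_i)$ is $A(\nu)\ge0$. It vanishes only for valuations centered in $U$, where the pair is snc. So the pair is dlt. ∎

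### 3.2. Singularities in codimension three

**Proposition 3.2.** *Every point $x\in Y_i$ of codimension at most three has a neighborhood with a finite Galois cover, étale in codimension one, which is smooth and on which the preimage of $D_i$ is snc.*

*Proof.* We begin with an observation.

**(S)** *Let $V$ be a variety with canonical singularities whose function field is finite over $K$. Suppose that $\omega$ is symplectic on its smooth locus, and that $V$ is singular at a point of codimension at most three. Then some singular point of $V$ is the center of a valuation that restricts to a symplectic valuation of $K$.*

Indeed, $\omega$ extends to every resolution of $V$ [GKKP11, Thm.1.4]. So the components of the singular locus have even codimension [N01] [Ka06], and one of them has codimension two. At its generic point $V$ has a Du Val singularity, and hence a crepant divisor $\tilde\nu$. Let $\nu$ be the restriction of $\tilde\nu$ to $K$, with ramification index $r$. Then $1=A(\tilde\nu)=rA(\nu)$, so $r=A(\nu)=1$ and $\nu$ is symplectic. This proves (S).

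All symplectic valuations are centered in the smooth set $U$. By (S), $Y_i\setminus D_i$ is smooth in codimension three. So let $x\in D_i$.

Near $x$, a multiple of each component of $D_i$ is principal. Extract the corresponding roots of their equations and normalize. We obtain a Galois cover $\tilde Y$, étale in codimension one and hence étale over $U$. The pair $(\tilde Y,\tilde D)$ is dlt, and the components of $\tilde D$ through a point $\tilde x$ over $x$ are Cartier.

Near $\tilde x$, the intersection of these components is normal and has the expected codimension [Ko13, Thm.4.16]. It is reduced as a scheme, since $\tilde Y$ is Cohen–Macaulay and the pair is snc at the generic point of the intersection. If $\tilde x$ has codimension at most one in it, the intersection is regular at $\tilde x$. Then $(\tilde Y,\tilde D)$ is snc at $\tilde x$.

One case remains: $\tilde x$ has codimension three and lies on a single component. Shrink $\tilde Y$ so that it is affine and $\tilde D=\{t=0\}$ is this component. It lies over a toric valuation $\nu_v$.

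The residue of $\omega$ is a multiple of $d\log z_v$. It is regular and nowhere zero on the part of $\tilde D$ where the pair is snc. As $\tilde D$ is normal, $z_v$ is a unit on $\tilde D$. After shrinking, extend it to a unit $z$ on $\tilde Y$. On the snc locus,
$$\omega=\lambda\, d\log t\wedge d\log z+\omega_0,$$
with $\lambda\ne0$ constant and $\omega_0$ regular.

Suppose that $\tilde Y$ is smooth at $\tilde x$. Then $\omega_0$ is regular there, and the form $t\,\omega^d$ does not vanish there. This forces $dt\neq0$ at $\tilde x$, and we are done.

Suppose instead that $\tilde Y$ is singular at $\tilde x$. Let $c$ be a value taken by $z$ on the closure $C$ of $\tilde x$, and put
$$V=\{z-c=tu\}\subset\tilde Y\times\mathbb A^1_u.$$
This is a Cohen–Macaulay variety birational to $\tilde Y$. Over the snc locus, $V$ is smooth and $\omega$ is symplectic, since $d\log t\wedge dz=dt\wedge du$. The rest of $V$ has codimension at least two, so $V$ is normal.

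The only valuation over $\tilde Y$ with $A=0$ is $\tilde D$, along which $u$ has a pole. So it has no center on $V$, and $V$ has canonical singularities.

Being a Cartier divisor in $\tilde Y\times\mathbb A^1$, the variety $V$ is singular along $(C\cap\{z=c\})\times\mathbb A^1$. This set has codimension at most three. By (S) we get a symplectic valuation whose center on $Y_i$ is outside $U$, a contradiction. ∎

The points having such a neighborhood form an open subset of $Y_i$ whose complement has codimension at least four. Let $\mathcal Y_i$ be its canonical smooth Deligne–Mumford stack [V89, Prop.2.8]. On $\mathcal Y_i$ the boundary is snc, and $\omega$ is a non-degenerate logarithmic form. Let $\mathcal Z_i$ be the common open substack of $\mathcal Y_i$ and $\mathcal Y_{i+1}$ obtained by deleting the exceptional loci. It contains $U$.

**Corollary 3.3.** $H^1(\mathcal Y_i,\mathcal O)=H^2(\mathcal Y_i,\mathcal O)=0$ *and* $H^1(\mathcal Z_i,\mathcal O)=0$.

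*Proof.* These groups can be computed on the coarse spaces. The varieties $Y_i$ and $Z_i$ are projective and rational, with rational singularities. So they are Cohen–Macaulay, and $\mathcal O$ has no higher cohomology on them. Deleting a subset of codimension at least $s$ does not change $H^j(\mathcal O)$ for $j\le s-2$. Take $s=4$ for $\mathcal Y_i$ and $s=3$ for $\mathcal Z_i$. ∎

## 4. Formal quantum coordinate changes

### 4.1. Fedosov structures

Let $V$ be a smooth variety or separated Deligne–Mumford stack, with an snc divisor and a closed non-degenerate logarithmic 2-form $\omega$. Write $\Omega^j$ for the logarithmic $j$-forms. The *Weyl bundle* is
$$\mathbb W=\widehat{\mathrm{Sym}}(\Omega^1)[[\hbar]],$$
with the fiberwise Moyal product, normalized by $[df,dg]=\hbar\{f,g\}$. Give $\Omega^1$ degree one and $\hbar$ degree two. The Koszul differential $\delta$ on $\mathbb W\otimes\Omega^\bullet$ is acyclic in positive form degrees.

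A *Fedosov connection* is a pair $(\nabla,r)$. Here $\nabla$ is a torsion-free symplectic logarithmic connection, with curvature $\hbar^{-1}[R_\nabla,\cdot]$ for a quadratic element $R_\nabla$. The form $r\in\mathbb W_{\ge2}\otimes\Omega^1$ satisfies
$$R_\nabla-\delta r+\nabla r+\tfrac1{2\hbar}[r,r]=0. \tag{4.1}$$
We identify $(\nabla+\hbar^{-1}[s,\cdot],r)$ with $(\nabla,r+s)$ for quadratic $s$. The central part of $r$ is kept as part of the data. The operator $\mathcal D=\nabla-\delta+\hbar^{-1}[r,\cdot]$ is flat. A *gauge transformation* $g\in\exp(\hbar^{-1}\mathbb W_{\ge3})$ acts by $r\mapsto r+\hbar g^{-1}\mathcal Dg$.

When $V$ is affine, or is $\mathrm{Spec}\,K$, the following hold.

- **(F1)** Fedosov connections exist. Taking the scalar part identifies the algebra $\mathcal A$ of flat sections with $\mathcal O[[\hbar]]$, and $\mathcal A$ is a quantization of $\mathcal O$. This is Fedosov's construction [F94], in the Lie algebroid form of [NT01].
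- **(F2)** Any two Fedosov connections are gauge equivalent. If they first differ in degree $j$, then by eq.(4.1) the difference is $\delta$-closed. So it equals $\delta h$ with $h\in\mathbb W_{j+1}$, and the transformation $e^{\pm h/\hbar}$ removes it.
- **(F3)** The stabilizer of a Fedosov connection is $1+\hbar\mathcal A$, because $\mathcal A\cap\mathbb W_{\ge3}=\hbar^2\mathcal A$.

A *Fedosov structure* on a general $V$ consists of Fedosov connections on an affine étale cover, glued by gauge transformations that satisfy the cocycle condition. Its flat sections form a sheaf of algebras $\mathcal A$. A *deformation* of a line bundle $L$ is a locally free right $\mathcal A$-module whose reduction modulo $\hbar$ is $L$.

**Lemma 4.1.** *If $H^2(V,\mathcal O)=0$, then Fedosov structures exist, and every line bundle has a deformation. If $H^1(V,\mathcal O)=0$, then both are unique up to isomorphism.*

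*Proof.* Choose local connections and gauge equivalences on overlaps, by (F1) and (F2). By (F3), the failure of the cocycle condition lies in $1+\hbar\mathcal A$. This group is complete, and is filtered with central quotients $\mathcal O$. So the obstruction at each order is a Čech class in $H^2(V,\mathcal O)$. Likewise, the obstruction to gluing local isomorphisms lies at each order in $H^1(V,\mathcal O)$. The argument for line bundles is the same. ∎

### 4.2. Charts and quantum mutations

A chart $\Gamma$ gives a flat connection $\nabla$, for which the elements $\xi_a=d\log X^a\in\mathbb W$ are parallel. The pair $(\nabla,0)$ is a Fedosov connection on every smooth toric model of $\Gamma$. Its flat sections include $\mathbf X^a=X^ae^{\xi_a}$.

Over $\mathrm{Spec}\,K$, the flat sections form the Moyal algebra $\mathcal K_\Gamma=K[[\hbar]]$. The skew field $\mathcal K_\Gamma[\hbar^{-1}]$ contains $\mathrm{Frac}(\mathcal X^q_\Gamma)$, with $q=e^{\hbar/2}$.

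Call an isomorphism $\mathcal K_{\Gamma'}\to\mathcal K_\Gamma$ *admissible* if it is induced by a gauge equivalence between the two flat connections. Admissible isomorphisms exist, are the identity modulo $\hbar$, and are closed under composition. Any two differ by conjugation by an element of $1+\hbar\mathcal K_\Gamma$.

**Lemma 4.2** (quantum mutations are admissible). *Write $z=z_v$ and $e=e_v$, and let $X'^a=X^a(1-z/c)^{v(a)}$. There is an admissible isomorphism with*
$$\mathbf X'^a\mapsto\mathbf X^aF^{q^e}(-\mathbf z/c;v(a)).$$
*It is induced by a power series in $\xi_{m_v}$ and $\hbar^{\pm1}$ whose coefficients are rational functions of $z$, with poles only at $z=c$.*

*Proof.* Put $p=\log z$ and $\xi=\xi_{m_v}$. Let $S(p)$ formally satisfy $S'=e^{-1}\log(1-z/c)$. The derivatives $S^{(j)}$ with $j\ge2$ are rational in $z$, with poles only at $c$.

With $n=\langle m_v,a\rangle$ we have $X'^a=X^ae^{nS'}$ and $\xi'_a=\xi_a+nS''\xi$. So the flat connection of $\Gamma'$ is $(\nabla,-\frac12S'''\xi^2\,dp)$. Put
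$$R=\sum_{j\ge3}S^{(j)}\xi^j/j!.$$
Then $(\nabla-\delta)R=-\frac12S'''\xi^2\,dp$, so $g=e^{R/\hbar}$ is a gauge equivalence between the two connections.

Conjugation by $g$ sends $X'^ae^{\xi'_a}$ to $X^a\exp(\xi_a+nS'(p+\xi))$. This is the conjugate of $\mathbf X^a$ by the formal expression $e^{S(\log\mathbf z)/\hbar}$.

The map in the statement is instead conjugation by $e^{\tilde S(\log\mathbf z)/\hbar}$, where
$$\tilde S(p+e\hbar)-\tilde S(p)=e\hbar\,S'(p+e\hbar/2),\qquad \tilde S=\frac{e\hbar\partial_p/2}{\sinh(e\hbar\partial_p/2)}\,S.$$
The difference $\tilde S-S$ is a series in the terms $\hbar^{2j}S^{(2j)}$, $j\ge1$. Multiplying $g$ by the flat section $e^{(\tilde S-S)(p+\xi)/\hbar}$ gives the required gauge transformation. ∎

We use Lem.4.2 to identify each $\mathcal K_{\Gamma_l}$ of §2.2 with $\mathcal K_\Gamma$. Under this identification,
$$\mathbf y_l=\mathbf y_{l+1}(1-q^{e_v}\mathbf z_v/c). \tag{4.2}$$

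**Definition 4.3** (standard orders). For a toric valuation or a divisor $\nu$ of $\mathbb T$, put $\Lambda_\nu=\mathcal O_\nu[[\hbar]]\subset\mathcal K_\Gamma$. For $\nu=\nu_{v,c,l}$, let $\Lambda_\nu\subset\mathcal K_\Gamma$ be the image of $\mathcal O_\nu[[\hbar]]\subset\mathcal K_{\Gamma_l}$.

For toric $\nu$ and $f\in\mathcal K_\Gamma$, let $\nu(f)$ be the infimum of $\nu$ on the coefficients of $f$.

**Lemma 4.4** (the standard Fedosov structure). *A standard model $Y$ has an open subset $Y^\circ$, with complement of codimension at least three, carrying a Fedosov structure with the following properties. It is the flat structure of $\Gamma$ away from the exceptional divisors. Its algebra at each divisor $\nu$ is $\Lambda_\nu$.*

*Proof.* Use the flat connection of $\Gamma$ away from the exceptional divisors, and that of $\Gamma_l$ on $V_l$. Open sets carrying different connections overlap only where $z_v\ne c$, so Lem.4.2 glues them. This gives a Fedosov structure on the complement of the nodes.

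It remains to extend it over the generic point of a node $C=E_l\cap E_{l+1}$. Take a small affine neighborhood $V$ of that point, and a Fedosov connection on $V$, with algebra $\mathcal A$. We construct an isomorphism between the two structures on $V\setminus C$, order by order.

Suppose that we have local isomorphisms $s_\alpha$ which differ on overlaps by $1+\hbar^n\eta_{\alpha\beta}+\cdots$. The obstruction to improving them is the class
$$\eta\in H^1(V\setminus C,\mathcal O)=H^2_C(V,\mathcal O).$$
By eq.(4.2), $\mathbf y_l$ is a section of the first structure on all of $V\setminus C$. Its images $s_\alpha(\mathbf y_l)$ differ by $\pm\hbar^{n+1}\{\eta_{\alpha\beta},y_l\}+\cdots$. So they glue to a section of $\mathcal A/\hbar^{n+1}$. This section extends to $V$, since $C$ has codimension two, and it lifts to $\mathcal A(V)$, since $V$ is affine. Hence $\{\eta,y_l\}=0$ in cohomology.

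The vector field $\{\cdot,y_l\}$ is transverse to $C$, because $\{y_l,y_{l+1}^{-1}\}$ is a unit near $C$. A transverse vector field strictly raises the pole order of every non-zero class in $H^2_C(V,\mathcal O)$. So $\eta=0$, and the induction continues. ∎

### 4.3. Transport through the flips

**Proposition 4.5** (formal quantum coordinate changes). *Let $\Gamma,\Gamma'$ be charts on $K$.*

1. *There is an admissible isomorphism $\widehat\Phi:\mathcal K_{\Gamma'}\to\mathcal K_\Gamma$ such that $\widehat\Phi(\Lambda'_\nu)=\Lambda_\nu$ for all toric and symplectic $\nu$. Among admissible isomorphisms, it is determined by this condition for the divisors of one smooth complete toric model of either chart.*
2. *For models as in Prop.2.4, $\widehat\Phi$ comes from an isomorphism of the standard Fedosov structures over $U^\circ=U\cap Y^\circ\cap Y'^\circ$. In particular it preserves $\nu(f)$ for toric $\nu$.*
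3. *Deformations over $Y^\circ$ and over $Y'^\circ$ of the same divisor class become isomorphic over $U^\circ$.*

*Proof.* We first prove uniqueness. Suppose that conjugation by $u\in1+\hbar\mathcal K_\Gamma$ preserves $\Lambda_\nu$ for every divisor $\nu$ of a toric model $P$ of $\Gamma$. If $u$ is not a scalar, rescale it to have the form $1+\hbar^nh+\cdots$ with $h\notin\mathbf k$. Then $\{h,\cdot\}$ preserves each $\mathcal O_\nu$.

On $\mathbb T$ this makes $dh$ regular, and hence $h$. Along $D_v$, the function $\{h,\log z_v\}$ is a non-zero multiple of $y\partial_yh$, so $h$ has no pole there either. Thus $h$ is constant, a contradiction. The argument for $\Gamma'$ is symmetric.

For existence, Cor.3.3 and Lem.4.1 give a Fedosov structure on each $\mathcal Y_i$. The structures on $\mathcal Y_i$ and $\mathcal Y_{i+1}$ are isomorphic on $\mathcal Z_i$. Also $H^1(Y^\circ,\mathcal O)=0$, so the structure on $\mathcal Y_0=Y$ restricts to the standard one on $Y^\circ$. The same holds for $Y'$. Composing these isomorphisms over $U^\circ$ gives $\widehat\Phi$, and it respects the orders at all divisors of $Y$.

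Any further toric or symplectic valuation becomes a divisor on larger compatible models. By uniqueness, enlarging the models does not change $\widehat\Phi$. This proves (1) and (2). For the last assertion of (2), note that a gauge transformation regular along $\nu$ acts $\mathcal O_\nu$-linearly on $\mathbb W$.

A divisor class defines a line bundle on each smooth stack $\mathcal Y_i$, and this line bundle has a deformation. By Lem.4.1, consecutive deformations are isomorphic on $\mathcal Z_i$. The first and last agree with the given ones on $Y^\circ$ and $Y'^\circ$. This proves (3). ∎

## 5. Naturality of quantum tori

### 5.1. Rationality in $q$

We need explicit deformations of line bundles. Let $G=\sum n_\nu\nu$ be a divisor on a standard model, supported outside $\mathbb T$. For each marked pair put
$$g_0=1,\qquad g_{l+1}=g_l\,\mathbf y_l^{\,a_l}\quad(0\le l\le k).$$
The function $y_l$ vanishes to order one along $E_{l+1}$, where $E_{k+1}$ means $D_v$. So we can choose the integers $a_l$ so that the classical limit of $g_{l+1}$ has order $-n_{E_{l+1}}$ along $E_{l+1}$. Define right modules
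$$\mathcal L_{G,\nu}=\begin{cases}\Lambda_\nu&\text{if }\nu\text{ is a divisor of }\mathbb T,\\ \{f:\nu(f)\ge-n_\nu\}&\text{if }\nu\text{ is toric},\\ g_l\Lambda_\nu&\text{if }\nu=E_l.\end{cases}$$

**Lemma 5.1.** *These modules are the localizations of a deformation $\mathcal L_G$ of $\mathcal O(G)$ over $Y^\circ$. If $G$ is the pullback of a toric divisor, and $X^b$ is a section of $\mathcal O(G)$, then $\mathbf X^b$ is a section of $\mathcal L_G$.*

*Proof.* Monomials of $v$-weight zero commute with $\mathbf z_v$, are unchanged by the mutations, and are units along each $E_l$. So the modules do not depend on the choice of $y$.

Away from the exceptional divisors they are locally generated by monomials. On $V_l$, and across the node $E_l\cap E_{l+1}$ when $l<k$, a generator is $g_{l+1}$ times a monomial in the $w_i$. This uses that $\mathbf y_l$ is a unit along $E_l$.

For a pullback we have $a_l=0$ for $l\ge1$. By eq.(4.2), monomials of non-negative $v$-weight lie in $\Lambda_{E_l}$. The last claim follows. ∎

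**Lemma 5.2** (leading coefficients). *Let $p\in U^\circ$ be a zero-dimensional stratum of $D$. Write $X'^a=\lambda X^bu$, with $\lambda\in\mathbf k^\times$ and $u\in1+\mathfrak m_p$. Then*
$$\widehat\Phi(\mathbf X'^a)\in X^b(\lambda+\mathfrak m_p[[\hbar]]).$$

*Proof.* Near $p$ both Fedosov structures are the flat ones, and $\widehat\Phi$ is induced by a gauge transformation $g$ that is regular at $p$.

All logarithmic derivatives of regular functions vanish at $p$. So $\xi'_a=\xi_b$ at $p$, the two flat connections agree at $p$, and $\nabla g$ vanishes at $p$. The gauge equation at $p$ therefore reads $\delta g(p)=0$, so $g(p)$ is a scalar.

Hence $X^{-b}g(X'^ae^{\xi'_a})g^{-1}$ takes the value $\lambda e^{\xi_b}$ at $p$. Its scalar part is $\lambda$. ∎

**Proposition 5.3** (rationality). *$\widehat\Phi(\mathbf X'^a)$ lies in $\mathrm{Frac}(\mathcal X^q_\Gamma)$ for every $a\in M'$.*

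*Proof.* Let $G'$ on $Y'$ be the pullback of a toric divisor that has $1$ and $X'^a$ among its sections. Choose $F\in K^\times$ such that $G=G'-\mathrm{div}F$ is supported outside $\mathbb T$. By Prop.4.5(3) and Lem.5.1, there is a unit $\mathbf F\in\mathcal K_\Gamma$ such that
$$\mathbf F\,\widehat\Phi(\mathcal L'_{G',\nu})=\mathcal L_{G,\nu}$$
for every divisor $\nu$ of $Y$. Along a toric divisor $\nu$, the element $\mathbf F$ is thus a monomial of order $\nu(F)$ times a unit of $\Lambda_\nu$.

For $b\in\{0,a\}$, let $H_b$ be the set of $f\in\mathcal K_\Gamma$ that satisfy the following conditions at the divisors $\nu$ of $Y$:
$$f\in\mathcal L_{G,\nu}\ \ (\nu\text{ symplectic}),\qquad \nu(f)\ge\nu(FX'^b)\ \ (\nu\text{ toric}).$$
We describe $H_b$ in each of the two charts.

*In the chart $\Gamma'$.* Write $f=\mathbf F\widehat\Phi(f')$. The conditions force the coefficients of $f'$ to be regular on $\mathbb T'$, with Newton polytopes contained in $\{b\}$. Conversely, $f'=\mathbf X'^b$ satisfies all the conditions, by Lem.5.1. So
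$$H_b=\mathbf k[[\hbar]]\cdot\mathbf F\,\widehat\Phi(\mathbf X'^b). \tag{5.1}$$

*In the chart $\Gamma$.* The conditions along $\mathbb T$ and $D$ say that $f$ is a Laurent polynomial with coefficients in $\mathbf k[[\hbar]]$, with exponents in a fixed bounded polytope.

Consider the condition along $E_l$. By eq.(4.2),
$$g_l^{-1}f=\sum_{s}\mathbf X_l^{s}\,\frac{p_s(\mathbf z_v)}{d_s(\mathbf z_v)},$$
where $s$ runs over finitely many representatives of $M/\mathbb Zm_v$. Each $d_s$ is a product of factors $1-q^jz_v/c$. The coefficients of the Laurent polynomial $p_s$ are $\mathbf k[q^{\pm1}]$-linear in those of $f$.

This element lies in $\Lambda_{E_l}$ if and only if the $\hbar$-expansion of each $p_s/d_s$ is regular at $z_v=c$. By division with remainder, that holds exactly when $d_s$ divides $p_s$. Indeed, a non-zero remainder has degree less than $\deg d_s$, so it produces a pole at its first non-zero order in $\hbar$.

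Thus $H_b$ is cut out by finitely many linear equations with coefficients in $\mathbf k[q^{\pm1}]$. By eq.(5.1) it has rank one. So $\mathbf F\widehat\Phi(\mathbf X'^b)$ is a scalar multiple of some $\mathbf P_b\in\mathcal X^q_\Gamma$, and
$$\mathbf P_0\,\widehat\Phi(\mathbf X'^a)=\kappa\,\mathbf P_a,\qquad\kappa\in\mathbf k((\hbar)).$$

Finally, expand both sides at a zero-dimensional stratum. Compare the terms of lowest weight, for a generic weight vector in the corresponding cone. By Lem.5.2, $\kappa$ equals $\lambda$ times a power of $q$ times a ratio of coefficients of $\mathbf P_0$ and $\mathbf P_a$. Hence $\kappa\in\mathbf k(q)$. ∎

### 5.2. Proof of the main theorem

*Proof of Thm.1.2.* Suppose first that $\mathbf k$ is algebraically closed and the form is non-degenerate. By Prop.5.3, $\widehat\Phi$ restricts to a homomorphism $\Phi^q_{\Gamma\Gamma'}$ between the skew fields. Property (N1) holds because $\widehat\Phi$ is the identity modulo $\hbar$.

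The conditions that characterize $\widehat\Phi$ in Prop.4.5(1) are stable under composition, and they hold for the identity map. This gives (N2), and shows that $\Phi^q_{\Gamma\Gamma'}$ is invertible. They are also invariant under isomorphisms of Poisson fields, including those that act non-trivially on $\mathbf k$. So the map depends only on the coordinate change formula, and is Galois equivariant.

A monomial coordinate change preserves the flat connection and the orders on a toric model. This gives the first part of (N3). For the second part, take $\Gamma'=\Gamma_1$ as in §2.2. The identification given by Lem.4.2 respects the orders at all divisors of a toric model of $\Gamma_1$. At $E_1$ this is Def.4.3, and at the other divisors the gauge transformation is regular. So this identification equals $\widehat\Phi$. The general mutation follows by taking inverses, factoring $1+cX^m$ into linear factors in $z_v$, and using (N2).

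For (N4), the substitution $\hbar\mapsto-\hbar$ is an anti-involution of $\mathbb W$. It preserves eq.(4.1) and fixes the flat connections of charts. The maps in Lem.4.2 commute with $*$, since $\tilde S$ is even in $\hbar$. Hence $*\circ\widehat\Phi\circ*$ is admissible and respects all standard orders, so it equals $\widehat\Phi$.

For arbitrary $\mathbf k$ and a non-degenerate form, construct the map over $\bar{\mathbf k}$. By Galois equivariance it descends to $\mathbf k$.

In general, let $M_0$ be the kernel of the form, and choose a splitting $M=M_0\oplus M_1$. The fraction field $\mathbf k_1$ of $\mathbf k[M_0]$ is the Poisson center of $K$, so it is the same for all charts. The lattice $M_1$ is a non-degenerate chart over $\mathbf k_1$, and its quantum torus has the same skew field of fractions as $\mathcal X^q_\Gamma$. Apply the previous case over $\mathbf k_1$; if $M_1=0$, use the identity map. A change of splitting is a monomial coordinate change over $\mathbf k_1$, so by (N3) it does not affect the result. ∎

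## 6. Consequences and conjectures

### 6.1. Automorphisms, Laurent rings and quantum traces

*Proof of Thm.1.1.* A Poisson automorphism $\phi$ gives a chart $\phi\Gamma$, with coordinates $\phi(X^a)$ and the same quantum torus as $\Gamma$. Put $\phi^q=\Phi^q_{\Gamma,\phi\Gamma}$. Then
$$(\phi\psi)^q=\Phi^q_{\Gamma,\phi\Gamma}\circ\Phi^q_{\phi\Gamma,\phi\psi\Gamma}=\phi^q\circ\psi^q.$$
The classical limit is given by (N1). Inner automorphisms preserve classical limits, so $\phi^q$ is inner only when $\phi$ is the identity. ∎

The maps $\Phi^q_{\Gamma\Gamma'}$ identify the skew fields of all charts. Call an element *Laurent for $\Gamma$* if it lies in $\mathcal X^q_\Gamma$.

**Corollary 6.1** (quantum Laurent phenomenon for arbitrary charts). *Let $\mathbf k$ be algebraically closed and the bracket non-degenerate. Let $\{\Gamma_i\}$ be a non-empty family of charts. Suppose that each prime divisor of the torus of $\Gamma'$ is a prime divisor of the torus of some $\Gamma_i$. Then an element that is Laurent for all $\Gamma_i$ is Laurent for $\Gamma'$.*

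*Proof.* Multiply the element $f$ by a power of $q-1$ so that it is a power series in $\hbar$. It then lies in $\Lambda_\nu$ for every divisor $\nu$ of $\mathbb T'$, and $\nu(f)>-\infty$ for all toric $\nu$. So in the chart $\Gamma'$ it is a Laurent polynomial with coefficients in $\mathbf k[[\hbar]]$.

It is also the unique solution of an equation $\mathbf Pf=\mathbf Q$ with $\mathbf P,\mathbf Q\in\mathcal X^q_{\Gamma'}$. Hence its coefficients lie in $\mathbf k(q)$. ∎

Thus a symplectic variety covered by log-canonical tori outside codimension two has a quantum algebra of functions that does not depend on the covering. All Poisson automorphisms of the variety act on this algebra.

We return to the setting of [K21]. For an ideal triangulation $\Delta$, the balanced exponent vectors form a lattice, on which $18$ times the exchange matrix is an integral form. This is a chart, whose quantum parameter is the $q^{1/18}$ of [K21]. In each of the four mutations that make up a flip, the relevant row of the exchange matrix is integral on this lattice, by [K21], and takes the value $\pm1$.

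By (N2) and (N3), the balanced quantum coordinate changes of [K21] are therefore instances of Thm.1.2. Combining this with the naturality theorem of [K21] gives the following.

**Corollary 6.2** (the $\mathrm{SL}_3$ quantum trace in every chart). *Let $\Gamma$ be any chart on the Poisson field of balanced Fock–Goncharov coordinates of a surface. Then $\Phi^q_{\Gamma\Delta}\circ\mathrm{Tr}_\Delta$ does not depend on the triangulation $\Delta$ without self-folded triangles. It defines a quantum trace with values in $\mathrm{Frac}(\mathcal X^q_\Gamma)$, natural under all changes of chart.* ∎

**Remark 6.3.** The primitivity of $v$ in (N3) matters. If a row of a skew-symmetric exchange matrix is $e$ times a primitive vector, with $e>1$, our map for that mutation is the $e$-th power of the one in (N3). It then differs from the quantum mutation of [FG09]. This happens for the Markov quiver. The two agree once frozen nodes are added to make the row primitive.

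### 6.2. Future perspectives

Our proof gives coefficients in $\mathbf k(q)$, and controls their denominators only at $q=1$. Applications at roots of unity call for more.

**Conjecture 6.4.** *Each $\Phi^q_{\Gamma\Gamma'}(\mathbf X'^a)$ can be written as $\mathbf P^{-1}\mathbf Q$, where $\mathbf P$ and $\mathbf Q$ have coefficients in $\mathbf k[q^{\pm1}]$ and $\mathbf P$ stays non-zero at every non-zero value of $q$.*

It would also be interesting to know which outer automorphisms of $\mathrm{Frac}(\mathcal X^q_\Gamma)$ arise from Thm.1.1, once the constants in the classical map are allowed to depend on $q$. Another question is whether the maps $\Phi^q_{\Gamma\Gamma'}$ for subtraction-free coordinate changes are implemented by unitary operators, as quantum mutations are in [FG09].
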